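# Filling In the Cusps of a Random Hyperbolic Surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take a Weil–Petersson random hyperbolic surface of genus $g$ with $n\le g^{1-\epsilon}$ cusps, and fill the cusps in. We prove that the resulting closed surface is Weil–Petersson distributed, up to $o(1)$ in total variation. In particular its spectral gap is $1/4-o(1)$. We deduce that the nonzero eigenvalues of the cusped surface below any $\lambda<1/4$ all come from "tangles," which are bounded clusters of cusps. We count these eigenvalues asymptotically for $\sqrt g\ll n\le g^{1-\epsilon}$. Two steps of the proof resemble the certification and side-stepping ideas of Friedman and Kohler.

## 0. Introduction

This article studies a random hyperbolic surface with many cusps relative to the closed surface beneath it.

Recall that a Weil–Petersson random closed surface of large genus $g$ has spectral gap close to the optimal value $1/4$. This remains true with $o(\sqrt g)$ cusps, while with many more than $\sqrt g$ cusps the gap closes. The problem we address is what happens beyond this threshold. Is the failure purely local, and how many small eigenvalues are there? We answer both questions for every power $n=g^\alpha$ with $1/2<\alpha<1$. This includes $\alpha=2/3$, the proportion of cusps in the congruence surfaces $X(N)$.

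Our notion of a tangle follows the work of Friedman and Kohler [FK] on random covers of graphs. They separate the spectrum of a base from the new spectrum, and they attribute outliers to rare small subgraphs, called tangles. They restrict their sums to *certified* terms, and they *side-step* coefficients that they cannot compute. We use the same terms, with the filling of cusps in place of a covering map.

Chapter 1 fixes terminology and outlines the proof. Chapter 2 proves the first theorem below, and Chapter 3 proves the other two.

### 0.1. The Main Theorems

Let $\mathbb P_{g,n}$ be the Weil–Petersson probability measure on the moduli space $\mathcal M_{g,n}$. A surface $Y\in\mathcal M_{g,n}$ is conformally $X\setminus P$, where $X$ is closed and $|P|=n$. We give $X$ its own hyperbolic metric and call it the *filling* of $Y$. Throughout, $\epsilon\in(0,1)$ is fixed and $n\le g^{1-\epsilon}$. "With high probability" means with probability tending to one as $g\to\infty$, uniformly in $n$.

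**Theorem 0.1.** *The total variation distance between $\mathbb P_{g,0}$ and the law of $X$ under $\mathbb P_{g,n}$ tends to zero as $g\to\infty$, uniformly for $n\le g^{1-\epsilon}$.*

Thus every high probability theorem about closed surfaces holds for $X$. For example, $\lambda_1(X)\ge 1/4-O(g^{-c})$ with high probability, by [HMT].

Let $N_Y(\lambda)$ count the eigenvalues of $Y$ in $(0,\lambda]$. For a finite subset $C$ of the hyperbolic disc $\mathbb D$, let $N_C(\lambda)$ be the same count for the complete hyperbolic metric on $\mathbb D\setminus C$. We call $C$ a *$\lambda$-tangle* if $N_C(\lambda)>0$, and we call $|C|-1$ its *order*. An *$R$-cluster* is a connected component of the graph on $P$ that joins points at distance at most $R$ in $X$.

**Theorem 0.2.** *Let $0<\lambda-\eta<\lambda+\eta<1/4$, and let $R$ be sufficiently large. With high probability every $R$-cluster lifts isometrically to $\mathbb D$, and*
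$$\sum_C N_C(\lambda-\eta)\le N_Y(\lambda)\le\sum_C N_C(\lambda+\eta),$$
*where $C$ runs over the $R$-clusters.*

A twice punctured disc has two cusps and one funnel. Let $\ell_\lambda$ be the length of the geodesic bounding the funnel when the bottom of the spectrum is $\lambda$.

**Theorem 0.3.** *If $n\le g^{1-\epsilon}$ and $n/\sqrt g\to\infty$, then for each $\lambda\in(0,1/4)$,*
$$\frac g{n^2}\,N_Y(\lambda)\longrightarrow\frac{\cosh(\ell_\lambda/2)-1}{4\pi^2}\quad\text{in probability.}$$

### 0.2. History of the Problem

For closed surfaces the gap $1/4-o(1)$ is due to Anantharaman and Monk [AM]. Hide, Macera and Thomas [HMT] obtained a polynomial rate.

Hide [Hi] began the study of growing $n$ and asked about $n\asymp g^{2/3}$. Shen and Wu [SW] showed that pairs of nearby cusps close the gap for $\sqrt g\ll n\ll g$, and they conjectured a gap of $1/4-o(1)$ for $n=o(\sqrt g)$. After progress in [HWX], this conjecture was proved by Huang [Hu]; see also He, Hide, Macera, Thomas, Wu and Zhang [H+]. Huang obtains $\mathbb E N_Y(\lambda)\le C(n+1)^2/g$ when $g\ge C(n+1)^2$. Wang et al. [W+] determine the limiting eigenvalue process at the critical scale and show that the gap vanishes above it.

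We claim no new spectral result about $Y$ for $n=O(\sqrt g)$. Above that scale we know of no earlier upper bound of the correct order for $N_Y(\lambda)$. Nor do we know an earlier determination of the law of $X$. The nearest result is that of Budd and Lions [BL], who find the length statistics of closed surfaces among the "tight" geodesics of surfaces with very many cusps. The comparison of cusped and filled metrics goes back to Brooks [Br].

## 1. Terminology and Outline of the Proof

### 1.1. Terminology and Standard Facts

A complete hyperbolic surface $Y$ has metric $\rho_Y|dz|^2$, area $dA_Y$, Laplacian $\Delta_Y\ge0$, and injectivity radius $r_Y$. Put $m=\min(1,r_Y)$. Constants in $\lesssim$ may depend on fixed parameters, but never on $g$, $n$, the surface, or the punctures.

**Puncturing.** Let $T\subset Y$ be discrete and $v=\log(\rho_{Y\setminus T}/\rho_Y)$. Put $\omega(t)=2\log\coth(t/2)$. The Schwarz lemma and the curvature equation give
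$$0\le v\le\omega(d_Y(\cdot,T)),\qquad \Delta_Yv+2(e^v-1)=4\pi\sum_{q\in T}\delta_q.\tag{1.1}$$

**The maximum principle.** Suppose $w$ is bounded above on an open subset of $Y$, is at most $0$ on its boundary, and satisfies $(\Delta_Y+c)w\le0$ where $w>0$, with $c>0$. Then $w\le0$. To see this, lift to $\mathbb D$ and subtract a small multiple of the radial solution of $(\Delta+c)h=0$, which tends to infinity.

**Quadratic differentials.** Let $\mathcal Q(Y)$ be the holomorphic quadratic differentials with $\|\phi\|^2=\int|\phi|^2/\rho_Y<\infty$. The map $\phi\mapsto\phi/\sqrt{\rho_Y}$ embeds $\mathcal Q(Y)$ in an $L^2$ space that is unchanged by puncturing. Let $\Pi_Y$ be the orthogonal projection onto its image.

On the disc, the Cauchy–Pompeiu formula reads
$$\phi(0)=\frac3\pi\int\phi\,(1-|z|^2)^2-\frac1\pi\int\bar\partial\phi\,\frac{(1-|z|^2)^3}z .$$
Summing over the deck group gives the usual Poincaré series for $\Pi_Y$. It also gives an operator $\mathcal C_Y$ with $(1-\Pi_Y)\phi=\mathcal C_Y\bar\partial\phi$ whenever $\phi$ is smooth and $\phi,\bar\partial\phi\in L^2$. With respect to $dA_Y$, the kernels of $\Pi_Y$, $\mathcal C_Y$ and $(\Delta_Y+2)^{-1}$ are bounded by a constant times
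$$\sum_{\gamma\in\pi_1Y}b(d(\tilde z,\gamma\tilde w)),\qquad b(t)=(1+1/t)e^{-2t}.\tag{1.2}$$

**Weights on the disc.** On $\mathbb D$, write $dx$ for hyperbolic area, $B(x)$ for the closed unit ball, and $\chi_x$ for its indicator. Let $h^*(x)=\sup_{B(x)}|h|$. Put
$$e_s(x,y)=e^{-sd(x,y)},\qquad e_s(x,T)=\sum_{q\in T}e_s(x,q),\qquad e_s(x,y,z)=e^{-s\operatorname{diam}\{x,y,z\}}.$$
For $1<t<s$ we have
$$\int e_s(x,y)e_t(y,z)\,dy\lesssim e_t(x,z),\qquad \int e_s(x,y)e_t(y,z,z')\,dy\lesssim e_t(x,z,z'),\tag{1.3}$$
$$\int e_t(x,y,z)\,dx\lesssim e_{t-1/2}(y,z).\tag{1.4}$$
The first bound follows in Fermi coordinates along $[x,z]$. It implies the second, since $e_t(y,z,z')$ is a minimum of three two-point weights. For (1.4), the points within distance $a$ of both $y$ and $z$ have area $\lesssim e^{a-d(y,z)/2}$.

### 1.2. Results That We Quote

We use Mirzakhani's integration formula [M] and the following facts. Here $V_{g,n}$ denotes Weil–Petersson volume and $\chi=2g-2+n$.

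**(A)** [AM, HMT] For each $\lambda<1/4$, we have $\mathbb P_{g,0}(\lambda_1\le\lambda)\to0$.

**(B)** [M, §3; MP, §3; SW, §3.1] Uniformly in $g$ and $n$,
$$V_{g,n+1}\asymp\chi V_{g,n},\quad V_{g-1,n+4}\le V_{g,n+2},\quad V_{g,n}\lesssim(4\pi^2)^\chi\chi!,\quad \frac{V_{g,n}(\vec\ell\,)}{V_{g,n}}\le\prod_i\frac{\sinh(\ell_i/2)}{\ell_i/2}.$$

**(C)** [MZ, Theorem 1.2 and Lemma 5.1] If $n=o(g)$, then
$$\frac{V_{g,n+1}}{V_{g,n}}\sim8\pi^2g,\quad V_{g,n}=(4\pi^2)^\chi\chi!\,e^{o(g)},\quad \frac{V_{g,n}(\ell,0,\dots,0)}{V_{g,n}}\to\frac{\sinh(\ell/2)}{\ell/2}.$$

**(D)** [BMM, PS] For $\lambda<1/4$ we have $N_C(\lambda)\le|C|-1$. When $|C|=2$, the bottom of the spectrum increases continuously and strictly from $0$ to $1/4$ with the funnel length. (In this case $\mathbb D\setminus C$ doubly covers a Hecke orbifold.)

### 1.3. Certified Volumes and Side-Stepping

**Definition 1.1.** Fix $M\ge1$. A set $S\subset\mathbb D$ is *certified* if every ball $B(x)$ contains at most $M$ of its points. A finite set $P\subset X$ is certified if its full preimage $\tilde P\subset\mathbb D$ is.

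This discards the crowded clusters of order at least $M$, and it is inherited by subsets. The certified part of the fibre of $\mathcal M_{g,n}$ over $X$ has a volume $Z_n(X)$. This *certified volume* plays the role of the certified trace of [FK], and we must show that it is nearly independent of $X$.

The ratio $Z_{j+1}/Z_j$ is, up to a small error, the area of $X$ times a function of $j/g$. As in [FK], we never compute this main term. It cancels when we compare two surfaces.

The analytic tools differ from those of [FK]. We show that two punctures at distance $d$ interact at rate $e^{-sd}$ for every $s<2$. By symmetry, three punctures interact at the same rate in their diameter. This is just enough for Stein's method, in the generator form of Barbour [Ba] (see [SS] for Gibbs processes), which replaces an expansion to high order.

## 2. The Filling Theorem

### 2.1. The Jacobian of One Puncture

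Let $Y$ be any complete hyperbolic surface and $p\in Y$. Put
$$u=\log(\rho_{Y\setminus p}/\rho_Y),\qquad f=1-e^{-u},\qquad K=\sqrt f\,\Pi_Y\sqrt f.$$
For a tangent vector $V$ at $p$, let $\nu(V)$ be the norm of the functional $\phi\mapsto\operatorname{Res}_p(\phi V)$ on $\mathcal Q(Y\setminus p)$. Define a measure on $Y$ by
$$\kappa_Y(dp)=\frac{\nu(\partial_z)^2}{\det(1-K)}\,|dz|^2 .$$

**Lemma 2.1.** *The following hold with absolute constants, for a unit vector $V$.*

1. *$K$ is trace class and $\det(1-K)\asymp1$.*
2. *We have $\nu(V)^2\asymp m(p)$. There is a Beltrami differential $\xi$, supported in the unit ball about $p$, with $\int|\xi|^2dA_{Y\setminus p}\lesssim m(p)$. It satisfies $\int\phi\xi=\operatorname{Res}_p(\phi V)$ for every $\phi$ holomorphic on that ball apart from a simple pole at $p$.*

*In particular $m\,dA_Y\lesssim\kappa_Y\lesssim dA_Y$.*

*Proof.* (1) Let $\beta$ be the diagonal of the kernel of $\Pi_Y$. A unit ball in the universal cover contains $O(1/m(z))$ lifts of $z$, so $\beta\lesssim1/m$. We have $\operatorname{Tr}K=\int f\beta\le\int u\beta$. Jensen's inequality, applied to an eigenbasis of $\Pi_Yf\Pi_Y$, gives $-\log\det(1-K)\le\int u\beta$. So it suffices to bound $\int u/m\,dA_Y$.

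Outside the unit ball $B$ about $p$, the maximum principle gives $u\lesssim(\Delta_Y+2)^{-1}1_B$. With (1.1), this shows $\int u\,dA_Y\lesssim1$, which handles the thick part.

The thin part consists of disjoint cylinders $Z=\{L\le1\}$ with metric $d\tau^2+L^2d\vartheta^2$. Here $L=e^{-\tau}$, or $L=\ell\cosh\tau$ with $\ell\le1/2$. On these cylinders $dA_Y/m\asymp d\tau\,d\vartheta$. Boundedly many of them come within distance $2$ of $p$, and each of those contributes $O(1)$ because $\int_0^\infty\omega<\infty$.

On any other cylinder, $(\Delta_Y+2)u\le0\le(\Delta_Y+2)L$. Hence $u\le L\max_{\partial Z}u$. Harnack's inequality gives $\max_{\partial Z}u\lesssim\int_Zu$. Thus $\int_Zu/m\lesssim\int_Zu$, and we sum over $Z$.

(2) For a small absolute $\delta$, the vector $V$ extends to a bounded holomorphic vector field on the $\delta$-ball about $p$. This is clear if the ball is an embedded disc; otherwise use a multiple of the rotation field of the cylinder containing it. Take $\xi=-\pi^{-1}\bar\partial(\zeta V)$, where $\zeta$ is a cutoff equal to $1$ on the $\delta/2$-ball. Stokes' theorem gives the residue identity. On the support of $\xi$, both $\xi$ and $u$ are bounded, and the area is $O(m(p))$. This gives the bound on $\xi$, and hence $\nu(V)^2\lesssim m(p)$.

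Conversely, lift $p$ to $0$ and let $\phi$ be the Poincaré series of $dz^2/z$. Write $t=d_Y(\cdot,p)$. The pointwise hyperbolic norm of $\phi$ has bounded integral and is $O((1+1/t)/m(p))$. Comparison with $\mathbb D\setminus0$ gives $e^{-u}\lesssim\min(1,t)$. Hence $\|\phi\|^2_{Y\setminus p}\lesssim1/m(p)$, so $\nu(V)^2\gtrsim m(p)$. ∎

We record two consequences. The operators $(1-K)^{-1}$ and $(1-f\Pi_Y)^{-1}=1+\sqrt f(1-K)^{-1}\sqrt f\,\Pi_Y$ are uniformly bounded. Also,
$$\nu(V)=\bigl\|\Pi_{Y\setminus p}\bigl(\bar\xi\sqrt{\rho_{Y\setminus p}}\bigr)\bigr\|\asymp\bigl\|\bar\xi\sqrt{\rho_{Y\setminus p}}\bigr\|.\tag{2.1}$$

**Lemma 2.2.** *The measure $\kappa_Y(dp)\,\kappa_{Y\setminus p}(dq)$ is symmetric in $p$ and $q$. For $g\ge3$, the Weil–Petersson volume on $\mathcal M_{g,n+1}$ is an absolute constant times $\kappa_Y(dp)\operatorname{vol}_{g,n}(dY)$.*

*Proof.* Choose $\phi_p\in\mathcal Q(Y\setminus p)$ with residue $1$ in a local coordinate. Consider the isomorphism $A:\mathcal Q(Y)\oplus\mathbb C\to\mathcal Q(Y\setminus p)$ given by $(\phi,a)\mapsto\phi+a\phi_p$. The Schur complement formula gives
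$$\det A^*A=\det(1-K)/\nu(\partial_z)^2 .$$
These Gram determinants multiply under composition. The composite map $(\phi,a,a')\mapsto\phi+a\phi_p+a'\phi_q$ is symmetric in $p$ and $q$, which proves the first claim.

The cotangent space of moduli space at $Y\setminus p$ is $\mathcal Q(Y\setminus p)$, and the Weil–Petersson cometric is a fixed multiple of our norm. The forgetful map pulls back covectors by the inclusion of $\mathcal Q(Y)$. Restriction to the fibre is a fixed multiple of the residue. A Hermitian volume density is the reciprocal of the Gram determinant of the covectors, which gives the second claim. ∎

### 2.2. Large Clusters and Short Loops Are Rare

In this section we show that little is lost by certification. We measure the short loops of $X$ by
$$\mathcal E(X)=1+\int_Xe^{-(2-\epsilon/2)r_X}\,dA_X .$$

**Lemma 2.3.** *Fix $k$ and $R$.*

1. *The expected number of points of $P$ with at least $k$ others within distance $R$ is $O(n(n/g)^k)$.*
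2. *The probability that $\mathcal E(X)\le g^{\epsilon/2}$ and $r_X(p)\le R$ for some $p\in P$ is $O(g^{-\epsilon/2})$.*

*Proof.* For $U\subset X$ let $h=(\Delta_X+1)^{-1}1_U$. Then $0\le h\le1$ and $\Delta_Xh\ge-h$. Testing (1.1) against $h$, and using $v\le e^v-1$, gives
$$\int h\,dA_Y\le\operatorname{area}(U)+4\pi\sum_{p\in P}h(p).\tag{2.2}$$

For (1), let $h_x$ correspond to the unit ball about $x$. Then $h_x\gtrsim1$ within distance $R$ of $x$. Let $T_k(n)$ be the expectation of $\sum\prod_{i=1}^kh_{p_0}(p_i)$, summed over distinct $p_0,\dots,p_k\in P$. Integrate out $p_k$, using Lemmas 2.1 and 2.2, (B) and (2.2). This gives
$$T_k(n)\le\frac{Cn}g\bigl((k+1)T_{k-1}(n-1)+T_k(n-1)\bigr).$$
Since $T_0(n)=n$ and $n/g\to0$, induction gives (1).

For (2), take $U=\{r_X\le R+1\}$, whose area is $O(\mathcal E(X))$. Let $T(n)$ be the expectation of $\sum_{p\in P}h(p)$ on the event $\mathcal E(X)\le g^{\epsilon/2}$, which depends only on $X$. The same argument gives $T(n)\lesssim(n/g)(g^{\epsilon/2}+T(n-1))$, and (2) follows. ∎

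Put $k_0=\lceil1/\epsilon\rceil$. It follows that, for each fixed $R$, with high probability
$$\text{every ball of radius }R\text{ in }X\text{ contains at most }k_0\text{ points of }P.\tag{2.3}$$

**Lemma 2.4.** *The lengths of the simple closed geodesics of $Y$ that are essential in $X$ have intensity $\lesssim\sinh^2(\ell/2)\,d\ell/\ell$.*

*Proof.* By the integration formula and (B), it suffices to bound the sum, over the topological types of such curves, of the volumes of the cut surfaces by $O(V_{g,n})$.

Suppose $g'\le g$ and $2g'-2+n'=\chi-k$ with $0\le k\le\chi/2$. Add $k+2$ cusps and then trade cusps for genus. By (B), this gives $V_{g',n'}\le C^{k+1}\chi^{-k}V_{g,n}$. The case $k=0$ handles the nonseparating type.

A separating curve has positive genus on both sides. Let the smaller side have Euler characteristic $-k$ and $i<k$ cusps. These types contribute, relative to $V_{g,n}$, at most
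$$\binom niC^kk!\,\chi^{-k}\le C^k(n/\chi)^i(k/\chi)^{k-i}.$$
For a small constant $c$, the sum over $i<k\le c\chi$ is bounded. For $c\chi<k\le\chi/2$, (B) and (C) bound the contribution by $2^ne^{o(g)}/\binom\chi k$, which is exponentially small. ∎

**Proposition 2.5.** *For each small $\sigma>0$ there is an $M$ such that, with probability $1-O_\epsilon(\sigma^2)-o(1)$, the systole of $X$ is at least $\sigma$, the set $P$ is certified, and $\mathcal E(X)\le g^{\epsilon/2}$.*

*Proof.* Assume (2.3), with $R$ large and chosen below.

Suppose $X$ has a closed geodesic shorter than $\sigma$. Its unit-width collar contains at most $k_0$ punctures. It therefore contains an essential annulus in $Y$ of modulus $\gtrsim1/\sigma$. So $Y$ has a simple closed geodesic of length $O(\sigma)$ that is essential in $X$. By Lemma 2.4 this has probability $O(\sigma^2)$. We now assume that the systole is at least $\sigma$. Then (2.3) makes $P$ certified, for some $M=M(\epsilon,\sigma)$.

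Take discs of a small fixed radius about the points of $P$, and repeatedly merge discs that meet. We obtain disjoint convex discs covering $P$, of radius at most $\sigma/10$, which fill at most half of any ball of radius $\sigma/2$. Outside them $\rho_Y\lesssim\rho_X$, by (1.1).

Let $z$ lie outside these discs, with $r=r_X(z)\le\log g$. The shortest essential loop at $z$ is simple and consists of two minimizing segments of length $r$. Push it off the discs by an isotopy, replacing chords by boundary arcs.

We bound its length in $Y$. Fix $R_1\le R/2$. Each piece of length $R$ of a minimizing segment passes within $R_1$ of at most $k_0$ punctures. The parts near those punctures add $O(R_1)$ to its length. Elsewhere, lengths grow by a factor of at most $e^{\omega(R_1)/2}$. Choosing first $R_1$ and then $R$ large, we obtain a simple loop at $z$, essential in $X$, of $Y$-length at most $2r+(\epsilon/8)\log g+O(1)$.

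Given a closed geodesic of length $\ell$, the points carrying a freely homotopic loop of length at most $L$ have area at most $2\ell\sinh(L/2)/\sinh(\ell/2)$. By Lemma 2.4, the expected sum of these areas is $O(e^L)$. Now $dA_X\le dA_Y$, and $r_X$ is Lipschitz. So, on our event, the set $\{r_X\le a\}$ has expected area $O(e^{2a}g^{\epsilon/8})$ for $a\le\frac12\log g$.

The remaining points contribute $O(g^{\epsilon/4})$ to $\mathcal E(X)$. Hence $\mathcal E(X)$ has expectation $O(g^{3\epsilon/8})$ on our event, and Markov's inequality finishes the proof. ∎

### 2.3. Locality in the Disc

We now fix $M$ and $\sigma$. For $S\subset\mathbb D$, let $\kappa(p|S)$ be the density of $\kappa_{\mathbb D\setminus S}$ with respect to the area of $\mathbb D$. The estimates below hold for every $s\in(1,2)$, so we may decrease $s$ slightly when using (1.3). They also hold for every $M$, so we may add a point to $S$.

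**Lemma 2.6.** *Let $Y=\mathbb D\setminus S$, with $S$ certified.*

1. *The operator $A$ with kernel (1.2) satisfies $\sup_{B(x)}A\chi_y\lesssim e_s(x,y)$.*
2. *The $j$-th singular value of $\chi_x\Pi_Y$ is $O(2^{-j})$.*
3. *The $Y$-area of $B(x)$ is bounded.*

*Proof.* (1) Let $h$ be the $s$-th power of a Poisson kernel of $\mathbb D$, chosen with $h(y)=1$ and $h(x)=e_s(x,y)$. Since $\rho_Y\ge\rho_{\mathbb D}$, we have $(\Delta_Y+s(s-1))h\ge0$. On the universal cover of $Y$, the mean of $h$ over the circle of radius $t$ about $z$ is therefore $O(h(z)e^{(s-1)t})$. As $s<2$, this gives $Ah\lesssim h$. Finally, $\chi_y\lesssim h$.

(2) Take $x=0$. Impose $j+O(1)$ linear conditions so that $\phi\in\mathcal Q(Y)$ has no poles within distance $5$ and vanishes to order $j$ at $0$. Some circle of radius between $4$ and $5$ stays a definite distance from $S$, and on it $|\phi|\lesssim\|\phi\|$. The Schwarz lemma gives $|\phi|\lesssim2^{-j}\|\phi\|$ on $B(0)$.

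(3) Test (1.1) against a smooth cutoff. ∎

By Schur's test, (1) bounds $\|\chi_x\Pi_Y\chi_y\|$ and $\|\chi_x\mathcal C_Y\chi_y\|$ by $O(e_s(x,y))$. An operator $A$ with uniformly exponentially decaying singular values has trace norm $\|A\|_1\lesssim\|A\|^{1-\eta}$ for each $\eta>0$. Hence also
$$\|\chi_x\Pi_Y\chi_y\|_1\lesssim e_s(x,y).\tag{2.4}$$

**Lemma 2.7.** *Let $S\subset S'$ be certified, possibly infinite, and let $T=S'\setminus S$. Put $Y=\mathbb D\setminus S$, $Y'=\mathbb D\setminus S'$ and $v=\log(\rho_{Y'}/\rho_Y)$.*

1. *At distance at least $1$ from $T$, we have $v\lesssim e_2(\cdot,T)$.*
2. *We have $\|\chi_x(\Pi_{Y'}-\Pi_Y)\|_1\lesssim e_s(x,T)$.*
3. *If $e_s(p,T)$ is small enough, then replacing $Y$ by $Y'$ changes each of $\nu$, $\det(1-K)$ and $\kappa(p|\cdot)$ by a factor $1+O(e_s(p,T))$.*

*Proof.* (1) Away from $T$, the function $v$ is a bounded subsolution of $\Delta_Y+2$. The Green functions of $\Delta_{\mathbb D}+2$ with poles in $T$ are supersolutions. Apply the maximum principle.

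(2) Write $\Pi'-\Pi=(1-\Pi)\Pi'-\Pi(1-\Pi')$. Multiplication by $e^{-v/2}$ maps the range of $\Pi$ into that of $\Pi'$, so
$$\Pi(1-\Pi')=\Pi(1-e^{-v/2})(1-\Pi').$$
Let $\zeta$ be a cutoff with bounded gradient, equal to $0$ within distance $1$ of $T$ and to $1$ beyond distance $2$. For $h$ in the range of $\Pi'$,
$$(1-\Pi)h=(1-\Pi)(1-\zeta e^{v/2})h+\mathcal C_Y(\bar\partial\zeta\cdot e^{v/2}h).$$
The three multipliers appearing here are $O(e_2(\cdot,T))$, by (1). Lemma 2.6(1) and (1.3) give the claim in operator norm. Lemma 2.6(2) then gives it in trace norm.

(3) The differential $\xi$ chosen for $Y$ also represents the residue on $Y'\setminus p$. So the claim for $\nu$ follows from (2.1), using (1) and (2) with $p$ added to both sets.

Let $u,f$ and $u',f'$ be the functions of Section 2.1 for $Y$ and $Y'$, and put $w=u-u'$. Since also $w=v-\log(\rho_{Y'\setminus p}/\rho_{Y\setminus p})$, the function $w$ is bounded. Subtracting the curvature equations gives
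$$\Delta_{Y'\setminus p}w+2(e^w-1)=2e^wf\,(1-e^{-v}).$$
By the maximum principle,
$$0\le w\lesssim(\Delta_{Y'\setminus p}+2)^{-1}\bigl[f(1-e^{-v})\bigr].$$
(The first inequality is the submultiplicativity of [KR].) By (1), we have $f,f'\lesssim e_2(\cdot,p)$. Lemma 2.6(1) now gives $\int w^*\lesssim e_s(p,T)$. Therefore
$$\|f\Pi-f'\Pi'\|_1\lesssim\int w^*(x)\|\chi_x\Pi\|_1\,dx+\int e_2(x,p)\|\chi_x(\Pi-\Pi')\|_1\,dx\lesssim e_s(p,T).$$
Since $\det(1-K)=\det(1-f\Pi)$ and $(1-f\Pi)^{-1}$ is bounded, the claim follows. ∎

Write $S+q$ for $S\cup\{q\}$, and put $D_qH(S)=H(S+q)-H(S)$. Set $c(p|S)=\kappa(p|S)$ if $S+p$ is certified, and $c(p|S)=0$ otherwise.

**Lemma 2.8.** *For certified sets $S\subset S'$, and for $S+q+q'$ certified,*
$$\int_{B(x)}c(p|S)\,dp\lesssim1,\qquad\int_{B(x)}|c(p|S')-c(p|S)|\,dp\lesssim e_s(x,S'\setminus S),$$
$$\int_{B(x)}|D_qD_{q'}c(p|S)|\,dp\lesssim e_s(x,q,q').$$

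*Proof.* The first bound follows from Lemmas 2.1 and 2.6(3). It implies the second unless the right side is small. In that case the two certification conditions agree, and Lemma 2.7(3) applies.

The second bound implies the third unless $x,q,q'$ are pairwise far apart. In that case all four certification conditions agree, and
$$D_qD_{q'}c=c\cdot\bigl[(e^\alpha-1)(e^{\alpha'}-1)+e^{\alpha+\alpha'}(e^\beta-1)\bigr].$$
Here $\alpha$, $\alpha'$ and $\beta$ are $D_q$, $D_{q'}$ and $D_qD_{q'}$ of $\log\kappa(p|S)$. Lemma 2.7(3) gives
$$|\alpha\alpha'|\lesssim e_s(x,q)e_s(x,q'),\qquad|\beta|\lesssim\min\bigl(e_s(x,q),e_s(x,q')\bigr).$$
By the symmetry in Lemma 2.2, we also have $\beta=D_pD_{q'}\log\kappa(q|S)$. Hence $|\beta|\lesssim e_s(q,q')$ as well. ∎

### 2.4. Passing to the Universal Cover

Let $X=\Gamma\backslash\mathbb D$ have systole at least $\sigma$. Put $t=2-\epsilon/4$ and
$$\Lambda(x)=\sum_{\gamma\ne1}e_{t-1/2}(x,\gamma x).$$
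The orbit of $x$ is $2r_X(x)$-separated. By the hyperbolic law of cosines, $O(e^{a-r_X(x)})$ of its other points lie at distance between $a$ and $a+1$ from $x$. Summing over $a\ge2r_X(x)$ gives
$$\int_X\Lambda\lesssim\mathcal E(X).\tag{2.5}$$

Let $\kappa_X(p|P)$ be the density of $\kappa_{X\setminus P}$ with respect to $dA_X$. Let $c_X(p|P)$ equal $\kappa_X(p|P)$ if $P+p$ is certified, and $0$ otherwise.

**Lemma 2.9.** *For certified $P$, we have $\int_X|c_X(p|P)-c(p|\tilde P)|\,dp\lesssim\mathcal E(X)$.*

*Proof.* Put $\bar\Lambda(p)=\int e_2(p,x)\Lambda(x)\,dx\gtrsim\Lambda(p)$. This function varies by a bounded factor on unit balls and also satisfies (2.5). Both densities have bounded mass on unit balls, and the two certification conditions agree where $r_X(p)>1$. So it suffices to prove, when $\bar\Lambda(p)$ is small, that
$$\kappa_X(p|P)=\bigl(1+O(\bar\Lambda(p))\bigr)\,\kappa(p|\tilde P).$$
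Let $Y=X\setminus P$ and $\hat Y=\mathbb D\setminus\tilde P$. Hats will denote the objects of Section 2.1 for $\hat Y$ and one lift of $p$.

*The factor $\nu$.* The kernel of $\Pi_{Y\setminus p}$ is the sum of the $\Gamma$-translates of the kernel of $\Pi_{\hat Y\setminus\Gamma p}$. Insert this in the square of (2.1), using $\hat\xi$. By (2.4), the terms $\gamma\ne1$ make a relative error $O(\Lambda(p))$. The term $\gamma=1$ is $\hat\nu^2(1+O(\Lambda(p)))$, by Lemma 2.7(3) with $T=\Gamma p\setminus p$.

*Replacing $f$ by a sum.* Put
$$U=\sum_\gamma\hat u\circ\gamma,\qquad F=\sum_\gamma\hat f\circ\gamma,\qquad H=\sum_{\gamma\ne\gamma'}(\hat f\circ\gamma)(\hat f\circ\gamma').$$
The function $w=U-u$ is bounded, and
$$\Delta_{\hat Y\setminus\Gamma p}w+2(e^w-1)=2e^w\cdot e^{-U}\Bigl[e^U-1-\sum_\gamma(e^{\hat u\circ\gamma}-1)\Bigr].$$
The expression after the dot is the probability that at least two of a family of independent events, of probabilities $\hat f\circ\gamma$, occur. So it lies in $[0,H]$. As before, $0\le w\lesssim(\Delta_{\hat Y\setminus\Gamma p}+2)^{-1}H$. Also $|f-F|\le w+H$. Unfolding gives
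$$\int_X(f-F)^*\lesssim\int_XH^*\lesssim\Lambda(p).$$
The proof of Lemma 2.6(2) applies to $Y$ too, since the systole is bounded below. Hence $\|(f-F)\Pi_Y\|_1\lesssim\Lambda(p)$, and we may replace $f$ by $F$ in the determinant.

*The determinant.* Let $Ah$ be $\sqrt{\hat f}$ times the lift of $\Pi_Yh$. Then $A^*A=\Pi_YF\Pi_Y$ and $AA^*=\hat K+W$, where
$$W=\sum_{\gamma\ne1}\sqrt{\hat f}\,\Pi_{\hat Y}\,\gamma\,\sqrt{\hat f}.$$
By (2.4),
$$\|\chi_xW\chi_y\|_1\lesssim e_1(p,x)\,e_1(p,y)\sum_{\gamma\ne1}e_{t-1/2}(x,\gamma y),$$
and the last sum is bounded. Integrating over $x=y$ gives $|\operatorname{Tr}W|\lesssim\bar\Lambda(p)$. Integrating over both variables, with (1.3), gives
$$\|W\|_2^2+\bigl\|\sqrt{\hat f}\,W\sqrt{\hat f}\bigr\|_1\lesssim\Lambda(p),$$
where $\|\cdot\|_2$ is the Hilbert–Schmidt norm. Finally, $(1-\hat K)^{-1}=1+\sqrt{\hat f}\,B\sqrt{\hat f}$ with $B$ uniformly bounded. Therefore
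$$\log\frac{\det(1-\hat K-W)}{\det(1-\hat K)}=-\operatorname{Tr}\bigl((1-\hat K)^{-1}W\bigr)+O(\|W\|_2^2)=O(\bar\Lambda(p)).\qquad∎$$

### 2.5. The Side-Stepping Argument

Let $\varphi(S)$ be the mean of $c(\cdot|S)$ over $B(0)$. For $\theta\ge0$, consider the birth and death generator
$$\mathcal L\psi(S)=-\sum_{q\in S}D_q\psi(S-q)+\theta\int c(p|S)\,D_p\psi(S)\,dp.$$

**Lemma 2.10.** *For every sufficiently small $\theta\ge0$ and every $\eta>0$, there are a number $a$ and a function $\psi$ of certified sets with*
$$|\mathcal L\psi-\varphi+a|\le\eta,\qquad|D_q\psi|\lesssim e_t(0,q),\qquad|D_qD_{q'}\psi|\lesssim e_t(0,q,q').$$
*The function $\psi$ is rotation invariant and depends only on the points in some ball. The constants do not depend on $\theta$ or $\eta$.*

*Proof.*Restrict to subsets of a large ball $\Omega$ about $0$, with births only in $\Omega$. This process has bounded rates, and from any state it reaches the empty set in unit time with probability bounded below. By Doeblin's theorem there is a bounded, rotation invariant solution of $\mathcal L_\Omega\psi=\varphi-a$.

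Apply $D_q$, and then $D_{q'}$, using the product rule $D_q(ch)=c(S+q)D_qh+(D_qc)h$. We obtain
$$(1-\mathcal M_1)D_q\psi=-D_q\varphi+\theta\int_\Omega D_qc(p|S)\,D_p\psi\,dp,$$
$$\begin{aligned}(2-\mathcal M_2)D_qD_{q'}\psi=-D_qD_{q'}\varphi+\theta\int_\Omega\bigl[&D_qc(p|S+q')\,D_{q'}D_p\psi+D_{q'}c(p|S+q)\,D_qD_p\psi\\&+D_qD_{q'}c(p|S)\,D_p\psi\bigr]dp.\end{aligned}$$
Here $\mathcal M_1$ and $\mathcal M_2$ are Markov generators acting on $S$. They have unit death rates, and birth rates $\theta c(p|S+q)$ and $\theta c(p|S+q+q')$ respectively. A coefficient vanishes whenever the difference that it multiplies involves an uncertified set.

The operator $(k-\mathcal M_k)^{-1}$ has norm at most $1/k$ on bounded functions. Choose $t<t_1<s<2$, and put
$$A_1=\sup\frac{|D_q\psi|}{e_{t_1}(0,q)},\qquad A_2=\sup\frac{|D_qD_{q'}\psi|}{e_t(0,q,q')}.$$
Both are finite. Lemma 2.8 and (1.3) give
$$A_1\le C+C\theta A_1,\qquad A_2\le C+C\theta(A_1+A_2).$$
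For small $\theta$, both are therefore bounded independently of $\Omega$.

Extend $\psi$ by $\psi(S)=\psi(S\cap\Omega)$. By Lemma 2.8, the equation now holds with error $O(e_{t_1}(0,S\setminus\Omega))$. This tends to zero uniformly as $\Omega$ grows. ∎

The *certified volume* of $X$ is
$$Z_j(X)=\int_{X^j}\prod_{i=1}^jc_X(p_i|p_1,\dots,p_{i-1})\,dp_1\cdots dp_j .$$

**Lemma 2.11 (Side-stepping).** *Let $X$ and $X'$ have genus $g$, systole at least $\sigma$, and $\mathcal E(X),\mathcal E(X')\le E$. If $nE/g$ is sufficiently small, then*
$$|\log Z_n(X)-\log Z_n(X')|\lesssim nE/g.$$

*Proof.* Fix $0\le j<n$. Let $\mathbb E_j$ be expectation under the normalized integrand of $Z_j(X)$, which is symmetric by Lemma 2.2. Put
$$F(P)=\int_Xc_X(p|P)\,dp,\qquad\mu(X)=Z_{j+1}(X)/Z_j(X)=\mathbb E_jF.$$
Most points $p$ have $r_X(p)>1$ and $d(p,P)>2$. Hence $F\asymp g$, by Lemma 2.1. Lemmas 2.8 and 2.9 give
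$$\int_X|D_qc_X(p|P)|\,dp\lesssim E.\tag{2.6}$$

*Step 1: a variance bound.* We claim that $|D_qH|\le L$ implies $\operatorname{Var}_jH\lesssim jL^2$. We use Dobrushin's coupling argument.

Consider the chain that resamples a uniformly chosen coordinate from its conditional law. Take two certified tuples at Hamming distance $h$. Apply (2.6), passing through their intersection: their conditional laws differ by $O(hE/g)$ in total variation. So one step can be coupled to leave an expected distance of at most
$$h-h/j+O(hE/g)\le(1-1/(2j))h.$$
The transition operator $\mathcal T$ therefore contracts Lipschitz constants by this factor. Now $\operatorname{Var}_jH$ is the sum over $k\ge0$ of the expected one-step conditional variances of $\mathcal T^kH$. The $k$-th term is $O(L^2(1-1/(2j))^{2k})$, which proves the claim.

*Step 2: bringing $\psi$ down to $X$.* Take $a$ and $\psi$ from Lemma 2.10, with $\eta=1/g$ and $\theta$ to be chosen. Let $\psi_x$ be $\psi$ recentred at $x$. Set
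$$\Psi(P)=\int_X\psi_x(\tilde P)\,dx,\qquad G(P)=\int_Xc_X(p|P)\,D_p\Psi(P)\,dp.$$
Adding lifts one at a time and unfolding, with (1.4), we get
$$|D_p\Psi|\lesssim1,\qquad|D_pD_q\Psi|\lesssim e_{t-1/2}(p,\Gamma q).$$
With (2.6), it follows that $|G/F|\lesssim1$, that $|D_qF|+|D_qG|\lesssim E$, and that $|D_q(G/F)|\lesssim E/g$.

Adding or removing all the lifts of $p$ changes $\psi_x$ by the sum of the separate changes, up to an error $O(\sum_{\gamma\ne\gamma'}e_t(x,\gamma p,\gamma'p))$. By (1.4), this error integrates over $x\in X$ to $O(\Lambda(p))$. Both $\sum_{p\in P}\Lambda(p)$ and $\int_Xc(p|\tilde P)\Lambda(p)\,dp$ are $O(E)$, by (2.5), certification, and the first bound of Lemma 2.8. Births at points with $r_X(p)\le1$ also contribute $O(E)$.

We can now integrate the equation of Lemma 2.10 over $X$ and use Lemma 2.9. The result is
$$F(P)-a\operatorname{area}(X)=-\sum_{p\in P}D_p\Psi(P-p)+\theta G(P)+O(E).\tag{2.7}$$

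*Step 3: taking expectations.* Given the other points, $p_i$ has density $c_X(\cdot|P-p_i)/F(P-p_i)$. Hence
$$\mathbb E_jD_{p_i}\Psi(P-p_i)=\mathbb E_j\bigl[(G/F)(P-p_i)\bigr]=\mathbb E_j[G/F]+O(E/g).$$
By Step 1,
$$\mathbb E_jG=\mu(X)\,\mathbb E_j[G/F]+\operatorname{Cov}_j(F,G/F),\qquad|\operatorname{Cov}_j(F,G/F)|\lesssim jE^2/g\lesssim E.$$
So (2.7) gives
$$\mu(X)=4\pi(g-1)\,a+O\bigl(E+|\theta\mu(X)-j|\bigr).$$
The same holds for $X'$, with the same $a$. Choose $\theta=j/\mu(X)$ and subtract. The unknown $a$ cancels, leaving
$$|\mu(X)-\mu(X')|\lesssim E+\theta\,|\mu(X)-\mu(X')|.$$
Since $\theta$ is small, $\mu(X)/\mu(X')=1+O(E/g)$. Multiply over $j<n$. ∎

### 2.6. Proof of Theorem 0.1

Fix $\sigma$, and take $M$ from Proposition 2.5. Let $\mathcal G$ be the set of closed surfaces with systole at least $\sigma$ and $\mathcal E\le g^{\epsilon/2}$.

Condition $\mathbb P_{g,n}$ on the event that $X\in\mathcal G$ and $P$ is certified. By Lemma 2.2, the law of $X$ then has density proportional to $Z_n(X)1_{\mathcal G}$ with respect to $\mathbb P_{g,0}$. By Lemma 2.11, $Z_n$ is constant on $\mathcal G$ up to a factor $1+O(g^{-\epsilon/2})$. So this law is within $O(g^{-\epsilon/2})$ of $\mathbb P_{g,0}$ conditioned on $\mathcal G$.

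By Proposition 2.5, applied with $n$ cusps and with none, both conditioning events have probability $1-O_\epsilon(\sigma^2)-o(1)$. Let $g\to\infty$, and then let $\sigma\to0$. ∎

## 3. Small Eigenvalues and Further Directions

### 3.1. Proof of Theorem 0.2

By Theorem 0.1 and (A), we may assume that $\lambda_1(X)>\lambda+\eta$. By Section 2.2, we may assume that all $R$-clusters have at most $k_0$ points, and that $r_X\ge10k_0R$ on $P$.

The $R/4$-neighbourhoods $\Omega_C$ of the clusters are then disjoint and lift isometrically to $\mathbb D$. On $\Omega_C$, the area forms of $Y$ and of $\mathbb D\setminus C$ agree within a factor $e^{\omega(3R/4)}$, by (1.1). The Dirichlet energy $\mathcal D$ is conformally invariant. So their Dirichlet eigenvalues on $\Omega_C\setminus C$ agree within the same factor.

Let $(Z,Z_0)$ be either $(Y,X)$ or $(\mathbb D\setminus C,\mathbb D)$. Write $\bar N$ for eigenvalue counts that include zero. Write $N_Z^{\rm Dir}$ for the Dirichlet count on the $R/4$-neighbourhood of the punctures. We claim that, for $R$ large and $\lambda'+\eta/4<1/4$,
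$$N_Z^{\rm Dir}(\lambda')\le\bar N_Z(\lambda')\le N_Z^{\rm Dir}(\lambda'+\eta/4)+\bar N_{Z_0}(\lambda'+\eta/4).\tag{3.1}$$

The first inequality is the min–max principle. For the second, choose $\zeta_0^2+\zeta_1^2=1$ with gradients $O(1/R)$. Here $\zeta_0$ vanishes within distance $R/8$ of the punctures, and $\zeta_1$ vanishes beyond distance $R/4$. Then
$$\mathcal D(h)\ge\mathcal D(\zeta_0h)+\mathcal D(\zeta_1h)-O(R^{-2})\|h\|_Z^2,\qquad\|\zeta_0h\|_Z^2\le e^{\omega(R/8)}\|\zeta_0h\|_{Z_0}^2.$$
Require $\zeta_1h$ and $\zeta_0h$ to be orthogonal to the respective eigenfunctions counted on the right of (3.1). For $R$ large this forces $\mathcal D(h)>\lambda'\|h\|_Z^2$ when $h\ne0$, which proves (3.1).

In the range we need, $\bar N_X=1$ and $\bar N_{\mathbb D}=0$. The upper bound of the theorem follows:
$$N_Y(\lambda)\le N_Y^{\rm Dir}(\lambda+\eta/4)\le\sum_CN_C(\lambda+\eta).$$

For the lower bound, (3.1) applied to each $\mathbb D\setminus C$ gives
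$$\sum_CN_C(\lambda-\eta)\le N_Y^{\rm Dir}(\lambda-\eta/2).$$
Puncturing adds total area $2\pi n$, so the sets $\Omega_C$ have total $Y$-area $O(n)=o(g)$. Subtracting the mean from a function supported on them therefore changes its norm by a factor $1-o(1)$. Thus $N_Y^{\rm Dir}(\lambda-\eta/2)\le N_Y(\lambda)$. ∎

### 3.2. Proof of Theorem 0.3

Let $\mathcal P(L)$ count the pairs of pants in $Y$ with two cusps and a boundary geodesic of length at most $L$. These were first counted in [SW]. The integration formula and (C) give
$$\mathbb E\mathcal P(L)=\binom n2\int_0^L\frac{V_{g,n-1}(\ell,0,\dots,0)}{V_{g,n}}\,\ell\,d\ell\sim\frac{n^2}g\cdot\frac{\cosh(L/2)-1}{4\pi^2}.$$
By (B) and (C), the expected number of ordered pairs of disjoint such pants is at most $(1+o(1))(\mathbb E\mathcal P(L))^2$.

Each of these pants meets $O_L(1)$ others. Indeed, if two of them meet, their boundaries cross. By the collar lemma, the first boundary then has a point where the injectivity radius is bounded below in terms of $L$. Distinct crossing geodesics give distinct loops of length at most $2L$ at that point.

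Since $n^2/g\to\infty$, Chebyshev's inequality now gives $\mathcal P(L)/\mathbb E\mathcal P(L)\to1$ in probability.

By Lemma 2.3(1), the expected number of points in clusters of size at least three is $O(n^3/g^2)=o(n^2/g)$. By (D) and the bound on meeting pants, these clusters contribute negligibly both to Theorem 0.2 and to $\mathcal P(L)$. Single points contribute nothing to Theorem 0.2.

For a two-point cluster $C$, let $\ell(C)$ be the funnel length of $\mathbb D\setminus C$. Take $R>4L$, and work on the event of Section 3.1.

If $\ell(C)\le L$, the funnel geodesic lies in $\Omega_C$. It yields a pair of pants in $Y$ with boundary length at most $e^{\omega(3R/4)/2}\ell(C)$.

Conversely, the boundary of a pair of pants counted by $\mathcal P(L)$ lifts to a closed curve of length at most $L$ in $\mathbb D$. So its two cusps lie in one cluster $C$. If $|C|=2$, then $\ell(C)\le L$ by the Schwarz lemma. The pair of pants is then determined by $C$, since its boundary lies in a disc containing no other puncture.

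By (D), a two-point cluster is a $\lambda'$-tangle exactly when $\ell(C)\le\ell_{\lambda'}$, and it then contributes one eigenvalue. Apply Theorem 0.2 and let $g\to\infty$, then $R\to\infty$, and then $\eta\to0$. The continuity of $\lambda\mapsto\ell_\lambda$ completes the proof. ∎

### 3.3. Remarks for Future Work

Our proof does not reach all $n=o(g)$. We need clusters of bounded size, and the exponents in (1.4) and (2.5) cost a small power of $g$. We expect Theorems 0.1 and 0.3 to extend to $n=o(g)$.

When $n$ is a small constant times $g$, the form of Lemma 2.11 suggests that the law of $X$ is still contiguous to $\mathbb P_{g,0}$. We have not proved this. It would imply that the filling has a nearly optimal spectral gap even at positive cusp density.
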